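\documentclass[3p,times,11pt,preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Mac}{\mathcal{M}}
\newcommand{\Kb}{\overline{K}}

\begin{document}
\begin{frontmatter}
\title{Green functions and Macdonald positivity for finite unitary reflection groups}
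\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green functions of a Weyl group come from Springer fibres, and the
Macdonald polynomials of a symmetric group come from the Hilbert scheme. We
construct Green functions and Macdonald polynomials for every finite unitary
reflection group and every real parameter, and we prove that their coefficients
are non-negative integers. The proof is case-free and rests on a Hodge
decomposition, obtained by linear algebra, of the simple lowest weight modules of
the rational Cherednik algebra. It includes a short proof of Haiman's positivity
theorem. We also obtain a semiorthogonal decomposition of the equivariant derived
category of the reflection representation, and a criterion for a subgroup of the
normaliser of a parabolic subgroup to act as a reflection group on its fixed
space.
\end{abstract}

\begin{keyword}
unitary reflection group\sep Green function\sep Macdonald polynomial\sep
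rational Cherednik algebra\sep parabolic subgroup
\par\leavevmode\emph{2020 Mathematics subject classification:} 20F55, 05E05, 16G99
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{sec:intro}
Throughout, $V$ is a complex vector space of dimension $\ell$ with a positive
definite hermitian form $(-,-)$, and $G$ is a finite group generated by unitary
reflections of $V$. We write $S$ for the symmetric algebra of $V$ and put
$A=S\rtimes G$. An irreducible character is identified with a module affording
it. The \emph{parabolic subgroups} of $G$ are the stabilisers of the vectors
of~$V$.

Krishnasamy and Taylor \cite{KT} extended Howlett's theorem \cite{Howlett} on the
normaliser of a parabolic subgroup $P$ to all such groups. They showed that
$N_G(P)=P\rtimes H$ and determined when $H$ acts on $\Fix_V(P)$ as a reflection
group. For a Weyl group, these actions are part of a much larger structure:
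Springer theory cuts the category of $A$-modules into strata which lie over the
spaces $\Fix_V(P)/H$ \cite{Kato,PVdB}, and the graded characters of the standard
modules are Green functions. For $\Sym(n)$ the Green functions have a two-variable
refinement, the Macdonald polynomials. A general unitary reflection group has
neither a flag variety nor a Hilbert scheme. The aim of this paper is to
show that it has these structures nonetheless.

We order $\Irr G$ by the eigenvalues $c(\chi)$ of a self-adjoint central linear
combination of the reflections. For every $G$ and every such order we prove the
following.
\begin{enumerate}[(i)]
\item There is a canonical basis of bigraded representations of $G$ satisfying
  Macdonald's two triangularity conditions (Theorem~\ref{thm:mac}).
\item The Green functions produced by the Lusztig--Shoji algorithm are
  polynomials with non-negative integer coefficients. They are the graded
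  multiplicities of explicit $A$-modules (Theorems \ref{thm:kostka}
  and~\ref{thm:green}).
\item The derived category of $A$ has a semiorthogonal decomposition indexed by
  the Calogero--Moser families (Theorem~\ref{thm:sod}).
\item At a smooth point of the Calogero--Moser space the corresponding piece is
  the derived category of the invariants of a subgroup of $H$ on $\Fix_V(P)$,
  and this subgroup acts as a reflection group (Theorem~\ref{thm:para}).
\end{enumerate}
All four results come from Theorem~\ref{thm:hodge}. It states that the
contravariant form on a simple lowest weight module of the rational Cherednik
algebra is a polarisation of a unique Hodge decomposition. No use is made of the
classification of reflection groups.

Macdonald positivity for $\Sym(n)$ is due to Haiman \cite{Haiman}; Gordon
\cite{GordonHC} gave a proof using Hodge modules. The wreath products $G(e,1,n)$
were treated by Bezrukavnikov and Finkelberg \cite{BF}, using reduction to
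positive characteristic and the order defined by $c$. These proofs depend on
geometry which is particular to those groups. The Lusztig--Shoji algorithm was
carried beyond Weyl groups by Geck and Malle \cite{GM} and by Shoji \cite{Shoji}.
Positivity is known for dihedral groups \cite{AA,Kato} and for certain orders on
the characters of $G(e,1,n)$ \cite{FI}. The homological form of the problem, and
the modules of \S\ref{sec:green}, are due to Kato \cite{Kato}. For Weyl groups
and for $G(e,1,n)$, decompositions of the kind in (iii) were found by Polishchuk
and Van den Bergh \cite{PVdB}. We know of no earlier general result of any of
these kinds. Our theorems concern the orders defined by $c$, and we make no claim
about the other orders considered in \cite{GM,Shoji}.

The idea that an invariant hermitian form should alternate in sign along a Hodge
filtration is that of Schmid and Vilonen \cite{SV}, and the identities
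\eqref{eq:kahler} below are modelled on the K\"ahler identities for systems of
Hodge bundles \cite{Simpson}. Proving Hodge--Riemann relations by an algebraic
induction is in the spirit of Elias and Williamson \cite{EW}. For background on
reflection groups see \cite{LT}, and for Cherednik algebras see \cite{BR,EG}.

\section{Dunkl operators and the Koszul complex}\label{sec:dunkl}
Let $x_1,\dots,x_\ell$ be an orthonormal basis of $V$, the form being linear in
its first argument. For a reflection $r\in G$ put $\zeta_r=\det r$ and choose a
root $a_r$ of length 1, so that $r(v)=v-(1-\zeta_r)(v,a_r)a_r$.

\begin{defn}
A \emph{real parameter} is a complex-valued function $\kappa$ on the reflections
of $G$, constant on conjugacy classes, such that
$\kappa(r^{-1})=\overline{\kappa(r)}$. The central element
$\mathbf z=\sum_r\kappa(r)r$ acts on $\chi\in\Irr G$ as a real scalar, which we
denote by~$c(\chi)$.
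\end{defn}

Fix a real parameter $\kappa$ and a real number $h$. The rational Cherednik
algebra $\HH_h$ is generated by $A$ and by commuting elements $y_1,\dots,y_\ell$,
which transform under $G$ as the dual basis of $V^*$, subject to
\begin{equation}\label{eq:rel}
 [y_i,x_j]=h\delta_{ij}-\sum_r\kappa(r)(1-\zeta_r)(a_r,x_i)(x_j,a_r)\,r .
\end{equation}
As a vector space it is $A\otimes\C[y_1,\dots,y_\ell]$ \cite[Theorem 1.3]{EG}.
It is graded, with $\deg x_i=1$ and $\deg y_i=-1$. For $\chi\in\Irr G$ the
projective $A$-module $M(\chi)=S\otimes\chi$ becomes an $\HH_h$-module when $y_i$
acts as the Dunkl operator
\begin{equation}\label{eq:dunkl}
 y_i(f\otimes u)=h\frac{\partial f}{\partial x_i}\otimes u
   -\sum_r\kappa(r)(a_r,x_i)\frac{f-rf}{a_r}\otimes ru .
\end{equation}

Because $\kappa$ and $h$ are real, $\HH_h$ has a conjugate-linear anti-involution
which interchanges $x_i$ with $y_i$ and inverts the elements of $G$. Hence a
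positive definite invariant form on $\chi$ extends uniquely to a $G$-invariant
hermitian form $\langle-,-\rangle$ on $M(\chi)$ for which $y_i$ is adjoint to
$x_i$. Its radical $\Rad_h(\chi)$ is the largest proper graded submodule. The
quotient $L=L_h(\chi)=\bigoplus_{n\ge0}L_n$ is simple, and the form is
non-degenerate on each isotypic component of each $L_n$.

Let $\Lambda V$ be the exterior algebra, with $V$ in degree 1 and with its usual
positive definite form. Let $\epsilon_i$ be multiplication by $x_i$ on
$\Lambda V$ and let $\iota_i$ be its adjoint. For a graded $A$-module $X$, the
homology of $X\otimes\Lambda V$ with respect to
$\partial=\sum_ix_i\otimes\iota_i$ is the graded $G$-module
$T_k(X)=\Tor^S_k(\C,X)$. If $X$ is finitely generated, the $k$th term of its
minimal graded projective resolution is $S\otimes T_k(X)$. Write $[X]$ for the
graded character of $X$, in the variable $q$, and $[X:\mu]$ for the coefficient
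of $\mu\in\Irr G$. Then
\begin{equation}\label{eq:euler}
 [X]\,E(q)=\sum_k(-1)^k[T_k(X)],\qquad\text{where}\quad
 E(q)=\sum_k(-q)^k\Lambda^kV .
\end{equation}

On $L\otimes\Lambda V$ the adjoint of $\partial$ is
$\delta=\sum_iy_i\otimes\epsilon_i$. Both operators commute with $G$ and preserve
the total degree.

\begin{defn}
With $\chi$ and $h$ fixed, the \emph{weight} of the $\mu$-isotypic component in
degree $n$ of a graded $G$-module is $m=hn+c(\mu)-c(\chi)$.
\end{defn}

\begin{lemma}[cf.\ {\cite[\S2]{DO}}]\label{lem:laplace}
On a component of $L\otimes\Lambda V$ of weight $m$ we have
$\partial\delta+\delta\partial=m$.
\end{lemma}

\begin{proof}
We have $\partial\delta+\delta\partial=\sum_ix_iy_i\otimes1+
\sum_{i,j}[y_i,x_j]\otimes\epsilon_i\iota_j$. Consider $L_d\otimes\Lambda^kV$. By
\eqref{eq:dunkl} the first sum is $hd+\mathbf z\otimes1-c(\chi)$. The reflection
$r$ acts on $\Lambda V$ as
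$1-(1-\zeta_r)\sum_{i,j}(a_r,x_i)(x_j,a_r)\epsilon_i\iota_j$, and so by
\eqref{eq:rel} the second sum is $hk-\sum_r\kappa(r)\,r\otimes(1-r)$. The total is
$h(d+k)+\sum_r\kappa(r)\,r\otimes r-c(\chi)$.
\end{proof}

When $h=0$ the invariants $S^G$ are central in $\HH_0$, so $L_0(\chi)$ has finite
dimension. Two characters $\chi$ and $\mu$ belong to the same
\emph{(Calogero--Moser) family} if the centre of $\HH_0$ acts in the same way on
$L_0(\chi)$ and $L_0(\mu)$ \cite{Gordon}. The element $\mathbf z-\sum_ix_iy_i$ is
central and acts on $L_0(\chi)$ as $c(\chi)$, so $c$ is constant on families. The
next lemma is a form of a result of Ciubotaru \cite{Ciubotaru}.

\begin{lemma}\label{lem:family}
Every constituent of $T_k(L_0(\chi))$ belongs to the family of $\chi$.
\end{lemma}

\begin{proof}
Since $\HH_0$ is free over $A$, the multiplicity space of $\mu$ is
$\Tor_k^{\HH_0}(R_\mu,L_0(\chi))$, where $R_\mu=\mu^*\otimes_A\HH_0$. A central
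element of degree 0 acts on $R_\mu$ as a scalar. Taking $k=0$ and $\chi=\mu$
shows that it acts on $L_0(\mu)$ as the same scalar. If the multiplicity space is
non-zero, it must also act on $L_0(\chi)$ as this scalar. Central elements of
non-zero degree annihilate both simple modules.
\end{proof}

\section{The Hodge decomposition}\label{sec:hodge}
In this section $h$ is any real number and $L=L_h(\chi)$.

\begin{thm}\label{thm:hodge}
There is a unique decomposition $L=\bigoplus_{j\ge0}L^j$ into mutually orthogonal
graded $G$-submodules such that
\begin{enumerate}[(i)]
\item the degree 0 part of $L$ is contained in $L^0$;
\item the form $(-1)^j\langle-,-\rangle$ is positive definite on $L^j$;
\item $V\cdot L^j\subseteq L^j\oplus L^{j+1}$.
\end{enumerate}
\end{thm}

\begin{proof}
We call $j$ the \emph{level} and argue by induction on the degree. Let $n>0$, and
suppose that levels have been defined in degrees less than $n$, with (iii)
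holding whenever both sides lie in these degrees. Fix $\mu\in\Irr G$, let $C_k$ be
the $\mu$-isotypic component of $L_{n-k}\otimes\Lambda^kV$, and let $m$ be its
weight. We have to decompose $C_0=\partial C_1$.

For $k\ge1$ the space $C_k$ is graded by level. It has a positive definite form
$\langle-,-\rangle_+$, for which distinct levels are orthogonal and which equals
$(-1)^j\langle-,-\rangle$ in level $j$. Adjoints and norms will refer to this form.
On $C_k$ with $k\ge2$ we may write $\partial=\alpha+\beta$, where $\alpha$
preserves the level and $\beta$ raises it by 1. Then $\delta=\alpha^*-\beta^*$ on
$C_k$ for $k\ge1$. Separating $\partial^2=0$ by level gives
$\alpha^2=\beta^2=\alpha\beta+\beta\alpha=0$ on $C_3$. In the same way
Lemma~\ref{lem:laplace} gives the following identities on $C_2$:
\begin{equation}\label{eq:kahler}
 (\alpha\alpha^*+\alpha^*\alpha)-(\beta\beta^*+\beta^*\beta)=m,\qquad
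 \alpha^*\beta+\beta\alpha^*=0,\qquad \beta^*\alpha+\alpha\beta^*=0 .
\end{equation}

Let $Y\subseteq C_1$ and $Z\subseteq C_2$ be the common kernels of $\alpha^*$ and
$\beta^*$. They are $G$-submodules graded by level. We have
$C_1=Y+\alpha C_2+\beta C_2$ and $C_2=Z+\alpha C_3+\beta C_3$, whence
\begin{equation}\label{eq:span}
 C_1=Y+\alpha Z+\beta Z+\alpha\beta C_3 .
\end{equation}
Now $\partial$ annihilates $\alpha\beta C_3=\partial\beta C_3$, and
$\partial\beta u=-\partial\alpha u$ for $u\in Z$. Therefore
$C_0=\partial Y+\partial\alpha Z$. Define
\begin{equation}\label{eq:levels}
 C_0^j=\begin{cases}
   \partial Y^{j}+\partial\alpha Z^{j-1}&m\ge0,\\
   \partial Y^{j-1}+\partial\alpha Z^{j-1}&m<0.
 \end{cases}
\end{equation}
The level $j$ part of \eqref{eq:span} shows that
$\partial C_1^j\subseteq C_0^j+C_0^{j+1}$, which is (iii).

To compute the form on $C_0$, observe that by Lemma~\ref{lem:laplace}
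\begin{equation}\label{eq:form}
 \langle\partial v,\partial w\rangle
   =m\langle v,w\rangle-\langle\delta v,\delta w\rangle\qquad(v,w\in C_1).
\end{equation}
If $v\in Y$, then $\delta v=0$ and $v$ is orthogonal to $\alpha Z$. Hence the
spaces $\partial Y^j$ are orthogonal to each other and to $\partial\alpha Z$, and
the form on $\partial Y^j$ is semidefinite, with the sign of $(-1)^jm$.

If $u\in Z$, then \eqref{eq:kahler} gives
\[
 \alpha^*\beta u=\beta^*\alpha u=0\qquad\text{and}\qquad
 \alpha^*\alpha u-\beta^*\beta u=mu .
\]
Thus for $u,u'\in Z$ we have $\langle\alpha u,\beta u'\rangle=0$,
$\delta\alpha u=\alpha^*\alpha u$ and $\delta\beta u'=-\beta^*\beta u'$. From
\eqref{eq:form},
\[
 \langle\partial\alpha u,\partial\alpha u'\rangle
 =-\langle\partial\alpha u,\partial\beta u'\rangle
 =-\langle\alpha^*\alpha u,\beta^*\beta u'\rangle .
\]
This vanishes if $u$ and $u'$ have different levels. Furthermore
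\[
 \langle\alpha^*\alpha u,\beta^*\beta u\rangle_+
 =\|\beta^*\beta u\|^2+m\|\beta u\|^2
 =\|\alpha^*\alpha u\|^2-m\|\alpha u\|^2,
\]
and this number is non-negative whatever the sign of $m$. Hence
$(-1)^j\langle-,-\rangle$ is positive semidefinite on $\partial\alpha Z^{j-1}$.

We have shown that the spaces $C_0^j$ are mutually orthogonal, that they span
$C_0$, and that $(-1)^j\langle-,-\rangle$ is positive semidefinite on $C_0^j$.
The form on $C_0$ is non-degenerate, so the sum is direct and (ii) holds. This
completes the construction.

For uniqueness, take any decomposition satisfying (i)--(iii) and assume that it
agrees with ours in degrees less than $n$. For this decomposition $\alpha$ and
$\beta$ are defined on every $C_k$, and all the identities above hold there. If
$u\in Z^{j-1}$, then $\partial\alpha u=\beta\alpha u$ has level $j$. If $v\in Y$,
then $\alpha^*\alpha v-\beta^*\beta v=mv$, and the two terms on the left are
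orthogonal because $\beta\alpha^*=-\alpha^*\beta=0$ on $C_0$. Hence
$\|\alpha^*\alpha v\|^2=m\|\alpha v\|^2$ and
$\|\beta^*\beta v\|^2=-m\|\beta v\|^2$. Thus $\beta v=0$ if $m\ge0$, and
$\alpha v=0$ if $m<0$. This forces \eqref{eq:levels}.
\end{proof}

From now on $\alpha$ and $\beta$ are differentials on the whole of
$L\otimes\Lambda V$, and \eqref{eq:kahler} holds on every component. By (iii),
each $L^j$ is a subquotient of $L$ as an $A$-module, and $\alpha$ is the Koszul
differential of $\bigoplus_jL^j$.

\begin{thm}\label{thm:vanish}
The homology of $\alpha$ vanishes in positive weight, and the homology of $\beta$
vanishes in negative weight. In weight $0$ both are isomorphic, as $G$-modules,
to the homology of $\partial$.
\end{thm}

\begin{proof}
Each component is a finite-dimensional complex with a positive definite form. So
the homology of a differential $d$ is isomorphic to the kernel of the positive
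semidefinite operator $\square_d=dd^*+d^*d$. By \eqref{eq:kahler},
\[
 \square_\alpha-\square_\beta=m\qquad\text{and}\qquad
 \square_\partial=\square_\alpha+\square_\beta .
\]
Therefore $\square_\alpha$ is invertible if $m>0$, $\square_\beta$ is invertible
if $m<0$, and the three kernels coincide if $m=0$.
\end{proof}

The lowest level has a description which does not mention Dunkl operators. Let
$N_h$ be the $A$-submodule of $M(\chi)$ generated by the components of positive
degree and weight $m\le0$. Let $N_h^-$ be the $A$-submodule generated by the
components of negative weight.

\begin{cor}\label{cor:lowest}
We have $N_h=N_h^-+\Rad_h(\chi)$ and $L^0\simeq M(\chi)/N_h$. All weights of
$T_k(M(\chi)/N_h)$ are non-positive, and its part of weight $0$ is a direct
summand of $T_k(L)$.
\end{cor}

\begin{proof}
Let $F=\bigoplus_{j>0}L^j$, and let $N$ be the kernel of
$M(\chi)\to L/F\simeq L^0$. The assertions about $T_k$ hold for $L^0$ by
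Theorem~\ref{thm:vanish}. In particular $N$, whose minimal generators form
$T_1(L^0)$, is contained in $N_h$.

The space $L^0$ is stable under the $y_i$, by (iii) and adjointness, and it is
positive definite. Let $v\in L^0$ be non-zero, of positive degree and of weight
$m$. Then $m\langle v,v\rangle=\sum_i\langle y_iv,y_iv\rangle$, and the $y_iv$
are not all zero because the form is non-degenerate. Thus $m>0$. Hence
$N_h\subseteq N$, and so $N=N_h$.

Finally, if $m\ge0$ and $j>0$, then \eqref{eq:levels} gives
$C_0^j=\partial Y^j+\partial\beta Z^{j-1}\subseteq V\cdot F$. Therefore $F$ is
generated by its components of negative weight, and $N=N_h^-+\Rad_h(\chi)$.
\end{proof}

\section{Macdonald positivity}\label{sec:mac}
\begin{defn}
Let $L^j_n$ be the part of $L_h(\chi)$ of degree $n$ and level $j$, and let
$\gamma_n^j$ be its character. The \emph{Hodge character} of $L_h(\chi)$ is
$\sum_{n\ge j\ge0}\gamma^j_n\,q^{n-j}t^j$. When $h=0$ it is a polynomial, which
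we call the \emph{Macdonald polynomial} $\Mac_\chi(q,t)$.
\end{defn}

Write $\mu\preceq\chi$ if either $c(\mu)<c(\chi)$ or $\mu$ is in the family of
$\chi$. This is a preorder, and its equivalence classes are the families.

\begin{thm}\label{thm:mac}
Let $G$ be a finite unitary reflection group with a real parameter. The
coefficients of the irreducible characters in $\Mac_\chi$ are polynomials in $q$
and $t$ with non-negative integer coefficients, and $\Mac_\chi(0,0)=\chi$.
Furthermore,
\begin{enumerate}[(i)]
\item $\Mac_\chi E(q)$ involves only characters $\mu\preceq\chi$;
\item $\Mac_\chi E(t)$ involves only characters $\mu\succeq\chi$;
\item the $\Mac_\psi$ with $\psi$ in the family of $\chi$ form a basis of the
  space of all $\C(q,t)$-linear combinations of characters which satisfy
  \textup{(i)} and \textup{(ii)}.
\end{enumerate}
In particular, if $\chi$ is alone in its family, \textup{(i)} and \textup{(ii)}
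determine $\Mac_\chi$ up to a scalar.
\end{thm}

\begin{proof}
The first sentence is immediate from the definition. Attach the monomial
$q^{n-j+k}t^j$ to $L_n^j\otimes\Lambda^kV$. The differential $\alpha$ preserves
these monomials, so $\Mac_\chi E(q)$ is the Euler characteristic of its homology.
Since $h=0$, the weight of $\mu$ is $c(\mu)-c(\chi)$, and (i) follows from
Theorem~\ref{thm:vanish} and Lemma~\ref{lem:family}. For (ii) use $\beta$ and the
monomials $q^{n-j}t^{j+k}$.

The elements $\Mac_\psi E(q)$, for $\psi\in\Irr G$, are linearly independent,
since their constant terms are. By (i), those with $\psi\preceq\chi$ span the
same space as the characters $\mu\preceq\chi$. Thus a linear combination of the
$\Mac_\psi$ satisfies (i) if and only if only terms with $\psi\preceq\chi$ occur.
Likewise it satisfies (ii) if and only if only terms with $\psi\succeq\chi$ occur.
The $\Mac_\psi$ form a basis of the whole space, and (iii) follows.
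\end{proof}

\begin{example}\label{ex:sym}
Let $G=\Sym(n)$ act on $\C^n$ and take $\kappa=-1$. For a partition $\lambda$,
the number $c(\lambda)$ is minus the sum of the contents, and so $c$ is strictly
decreasing for the dominance order. Every $L_0(\lambda)$ affords the regular
representation and every family is a singleton \cite{EG,Gordon}.

Regard the modified Macdonald polynomial $\tilde H_\lambda(q,t)$ as a combination
of characters. By \cite[Proposition 2.1.1]{Haiman},
$\tilde H_\lambda E(q)$ involves only partitions which dominate $\lambda$,
$\tilde H_\lambda E(t)$ involves only partitions which dominate $\lambda'$, and
the trivial character has coefficient 1 in $\tilde H_\lambda$. Now $E(t)$ is
$(-t)^nE(t^{-1})$ times the sign character. Therefore
$\tilde H_\lambda(q,t^{-1})$ satisfies (i) and (ii), and so it is a multiple of
$\Mac_\lambda$. The trivial character occurs once in $L_0(\lambda)$, so the
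multiplier is the inverse of a monomial. It follows that the Kostka--Macdonald
polynomials have non-negative integer coefficients. This is the theorem of
Haiman.
\end{example}

\begin{rem}\leavevmode
\begin{enumerate}[(i)]
\item Let $x_i'$ be the part of $x_i$ which preserves the level and let $y_i''$
  be the part of $y_i$ which lowers it. Separating the relations of $\HH_h$ by
  level shows that these $2\ell$ operators commute. So $\Mac_\chi$ is the
  character of a bigraded module for $\C[V\oplus V^*]\rtimes G$, as are the
  characters of the Garsia--Haiman modules.
\item For any $h$, setting $t=-q$ in the Hodge character gives the signature
  character studied in \cite{ES}. Suppose that no weight in positive degree is
  zero. By Theorem~\ref{thm:vanish}, the coefficient of $\mu$ in total degree $n$
  vanishes after multiplication by $E(q)$ if $m>0$, and after multiplication by
  $E(t)$ if $m<0$. These equations determine the signature recursively from the
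  character table of $G$.
\end{enumerate}
\end{rem}

\section{Green functions}\label{sec:green}
\subsection{Kostka modules}
The following modules are instances of the traces introduced by Kato \cite{Kato}.

\begin{defn}
Let $K(\chi)$ be the quotient of $S\otimes\chi$ by the $A$-submodule generated by
the constituents $\mu$ with $c(\mu)<c(\chi)$. Let $\Kb(\chi)$ be the quotient by
the $A$-submodule generated by the constituents $\mu$ of positive degree with
$c(\mu)\le c(\chi)$.
\end{defn}

\begin{thm}\label{thm:kostka}
Let $G$ be a finite unitary reflection group with a real parameter.
\begin{enumerate}[(i)]
\item For $k>0$, every constituent $\mu$ of $T_k(K(\chi))$ satisfies
  $c(\mu)<c(\chi)$.
\item For $k\ge0$, every constituent $\mu$ of $T_k(\Kb(\chi))$ satisfies
  $\mu\preceq\chi$.
\item The module $\Kb(\chi)$ has finite dimension, and
  $[\Kb(\chi)]=\Mac_\chi(q,0)$.
\item $\Kb(\chi)=M(\chi)/\sum_{h\ge0}\Rad_h(\chi)$.
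\end{enumerate}
\end{thm}

\begin{proof}
We have $\Kb(\chi)=M(\chi)/N_0$, so (ii) and (iii) follow from
Corollary~\ref{cor:lowest} and Lemma~\ref{lem:family}.

If $h>0$ and $n>0$, then $hn+c(\mu)-c(\chi)\le0$ implies $c(\mu)<c(\chi)$. Hence
$N_h\subseteq N_0^-$. The module $N_0^-$ is generated by finitely many components
of negative weight for $h=0$, and their weights remain negative for small $h>0$.
For such $h$ we have $N_h=N_0^-$, that is, $K(\chi)=M(\chi)/N_h$. As
$T_k(K(\chi))$ lies in positive degrees when $k>0$, Corollary~\ref{cor:lowest}
gives (i).

By definition $N_h^-=\sum_{h'>h}N_{h'}$, and so
$N_h=\Rad_h(\chi)+\sum_{h'>h}N_{h'}$. The module $N_h$ is zero for large $h$.
Above any positive bound it changes only at the finitely many values of $h$ for
which some weight of positive degree vanishes. Descending induction over these
values gives $N_h=\sum_{h'\ge h}\Rad_{h'}(\chi)$ for $h>0$, and then the same
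formula follows for $h=0$.
\end{proof}

Thus $\Kb(\chi)$ is the largest common quotient, as an $A$-module, of the simple
modules $L_h(\chi)$ with $h\ge0$.

\subsection{The Lusztig--Shoji algorithm}
Let $\Omega$ be the matrix with entries $\Omega_{\chi\mu}=[S\otimes\chi:\mu]$. If
$d_1,\dots,d_\ell$ are the degrees of $G$, then $\prod_i(1-q^{d_i})\,\Omega$ is a
matrix of fake degrees of tensor products. List the characters by increasing
value of $c$, and let those with equal value form a block. Since
$\Omega\equiv I\pmod q$, there is a unique factorisation
\begin{equation}\label{eq:LS}
 \Omega={}^t\Pi^-\,D\,\Pi^+
\end{equation}
in which $D$ is block diagonal and $\Pi^\pm$ are block upper triangular with
identity diagonal blocks. Up to normalisation this is the equation solved by the
Lusztig--Shoji algorithm \cite{GM,Kato,Shoji}, and the entries of $\Pi^\pm$ are
the \emph{Green functions}. A priori they are only rational functions of $q$.

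The conjugate $\bar\kappa$ is again a real parameter. We mark the objects
associated with it by a prime, so that $c'(\bar\chi)=c(\chi)$.

\begin{thm}\label{thm:green}
For every finite unitary reflection group and every real parameter,
\[
 \Pi^+_{\chi\mu}=[\Kb(\chi):\mu]\qquad\text{and}\qquad
 \Pi^-_{\chi\mu}=[\Kb'(\bar\chi):\bar\mu].
\]
Hence the Green functions are polynomials with non-negative integer coefficients.
If $c(\mu)=c(\chi)$, then $D_{\chi\mu}=[K(\chi):\mu]$, and this is zero unless
$\mu$ and $\chi$ lie in the same family. The entries of $D^{-1}$ and of
$\prod_i(1-q^{d_i})\,D$ belong to $\Z[q]$.
\end{thm}

\begin{proof}
Define $\Pi^+$, $\Pi^-$ and $D$ by the formulas in the statement. The matrices
$\Pi^\pm$ have the required shape by the definition of $\Kb$. We must verify
\eqref{eq:LS}.

For $c(\mu)=c(\chi)$ let $\tau_{\chi\mu}\in\Z[q]$ be the coefficient of $\mu$ in
$[\Kb(\chi)]E(q)$, and put $\tau_{\chi\mu}=0$ otherwise. By
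Theorem~\ref{thm:kostka}(ii), $\tau_{\chi\mu}=0$ unless $\mu$ is in the family of
$\chi$. Consider
\[
 X=[\Kb(\chi)]-\sum_\mu\tau_{\chi\mu}[K(\mu)].
\]
It involves only characters $\nu$ with $c(\nu)\ge c(\chi)$. By \eqref{eq:euler}
and Theorem~\ref{thm:kostka}, $XE(q)$ involves only characters $\nu$ with
$c(\nu)<c(\chi)$. But $X$ and $XE(q)$ have the same term of lowest degree, so
$X=0$. Taking the coefficients of the characters in the block of $\chi$ gives
$\tau D=I$. Hence $D$ has the stated block structure, $D^{-1}=\tau$, and
$[K(\chi):\mu]=(D\Pi^+)_{\chi\mu}$ for all $\mu$.

Let $\Theta_{\chi\mu}$ be the coefficient of $\mu$ in $[K(\chi)]E(q)$, so that
$[K(\chi)]=\sum_\mu\Theta_{\chi\mu}[S\otimes\mu]$. By
Theorem~\ref{thm:kostka}(i), $\Theta$ is block lower triangular with identity
diagonal blocks, and we have shown that $\Omega=\Theta^{-1}D\Pi^+$. Now
$\Omega_{\bar\chi\bar\mu}=\Omega_{\mu\chi}$, so the same argument applied to
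$\bar\kappa$ gives a factorisation of ${}^t\Omega$ whose last factor is $\Pi^-$.
By uniqueness, $\Theta^{-1}={}^t\Pi^-$. Finally, $K(\chi)$ is finitely generated
over the polynomial ring $S^G$, which gives the assertion about
$\prod_i(1-q^{d_i})\,D$.
\end{proof}

\subsection{The derived category}
Let $\mathcal D$ be the bounded derived category of finitely generated
$A$-modules, that is, of $G$-equivariant coherent sheaves on $V^*$. For a family
$\mathcal F$, let $\mathcal D_{\mathcal F}$ be the thick subcategory generated by
$K_{\mathcal F}=\bigoplus_{\chi\in\mathcal F}K(\chi)$, and put
$B_{\mathcal F}=\End_A(K_{\mathcal F})^{\mathrm{op}}$.

\begin{thm}\label{thm:sod}
The subcategories $\mathcal D_{\mathcal F}$ generate $\mathcal D$, and
$\Hom(\mathcal D_{\mathcal F},\mathcal D_{\mathcal F'})=0$ whenever
$\mathcal F\ne\mathcal F'$ and $c(\mathcal F)\le c(\mathcal F')$. The algebra
$B_{\mathcal F}$ is finite over $S^G$ and has finite global dimension, and
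$\mathcal D_{\mathcal F}$ is equivalent to the bounded derived category of
finitely generated $B_{\mathcal F}$-modules.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:kostka}(i), $K(\chi)$ has a finite projective resolution
which begins with $S\otimes\chi$ and whose other terms are sums of modules
$S\otimes\mu$ with $c(\mu)<c(\chi)$. By induction on $c(\chi)$, the modules
$S\otimes\mu$ with $c(\mu)\le c(\chi)$ generate the same subcategory as the
corresponding $K(\mu)$. Since $A$ has finite global dimension, the $K(\mu)$
generate $\mathcal D$.

The resolution also shows that if $X$ is an $A$-module with no constituent $\mu$
such that $c(\mu)<c(\chi)$, then
\begin{equation}\label{eq:ext}
 \Hom_A(K(\chi),X)=\Hom_G(\chi,X)\quad\text{and}\quad
 \Ext^k_A(K(\chi),X)=0\quad(k>0).
\end{equation}
Take $X=K(\psi)$ with $c(\psi)\ge c(\chi)$. With Theorem~\ref{thm:green} this
proves the semiorthogonality. It also shows that $K_{\mathcal F}$ has no higher
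self-extensions, so $\mathcal D_{\mathcal F}$ is equivalent to the category of
perfect complexes over $B_{\mathcal F}$.

The algebra $B_{\mathcal F}$ is finite over $S^G$ and non-negatively graded, with
$\C^{\mathcal F}$ in degree 0. It remains to show that its graded simple modules
are perfect. Let $\psi\in\mathcal F$. By Theorem~\ref{thm:kostka}(ii),
$\Kb(\psi)$ lies in the subcategory generated by the $K(\chi)$ with
$c(\chi)\le c(\psi)$. For these $\chi$, \eqref{eq:ext} shows that
$\Ext^*_A(K(\chi),\Kb(\psi))$ is zero if $\chi\ne\psi$ and is one-dimensional if
$\chi=\psi$. Therefore $\Kb(\psi)$ belongs to $\mathcal D_{\mathcal F}$ and
corresponds to the graded simple module indexed by $\psi$.
\end{proof}

\section{Parabolic subgroups and their normalisers}\label{sec:para}
A simple $\HH_0$-module has dimension at most $|G|$. Suppose that
$\dim L_0(\chi)=|G|$. This is equivalent to the smoothness of the spectrum of the
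centre at the corresponding maximal ideal $\mathfrak m$. It implies that
$\HH_0/\mathfrak m\HH_0$ is a full matrix algebra (see \cite[Theorem~1.7]{EG} and
\cite{BG}), and hence that $\{\chi\}$ is a family.

\begin{defn}
Let $P$ be a parabolic subgroup of $G$ and let $\psi\in\Irr P$. The pair
$(P,\psi)$ \emph{leads to} $\chi$ if $\chi$ is a constituent of $\Ind_P^G\psi$
and no constituent has a smaller value of $c$.
\end{defn}

For example, $(G,\chi)$ leads to $\chi$. By \cite{KT} we may write
$N_G(P)=P\rtimes H$. Let $H_\psi$ be the stabiliser of $\psi$ in $H$.

\begin{thm}\label{thm:para}
Suppose that $\dim L_0(\chi)=|G|$. Among the pairs which lead to $\chi$, choose
$(P,\psi)$ with $P$ of least rank. Then
\begin{enumerate}[(i)]
\item $(P,\psi)$ is unique up to conjugacy, and $\chi$ occurs once in
  $\Ind_P^G\psi$;
\item $\End_A(K(\chi))$ is isomorphic to the ring of invariants of $H_\psi$ in
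  the symmetric algebra of $\Fix_V(P)$;
\item $H_\psi$ acts on $\Fix_V(P)$ as a reflection group.
\end{enumerate}
\end{thm}

\begin{proof}
Put $B=\End_A(K(\chi))=\Hom_G(\chi,K(\chi))$. We first show that $B$ is a
polynomial ring; compare Bellamy's theorem \cite{Bellamy} on the endomorphisms of
$M(\chi)$. The centre of $\HH_0$ acts on $M(\chi)$ by $A$-endomorphisms, and
therefore it maps to $B$. The image of $\mathfrak m$ lies in positive degrees. The
module $M(\chi)/\mathfrak mM(\chi)$ is a sum of copies of $L_0(\chi)$, and
$\Hom_{\HH_0}(M(\chi),L_0(\chi))=\C$, so $\mathfrak mM(\chi)=\Rad_0(\chi)$. By
Corollary~\ref{cor:lowest},
\[
 K(\chi)/\mathfrak mK(\chi)=M(\chi)/(N_0^-+\Rad_0(\chi))=\Kb(\chi).
\]
Since $\chi$ occurs once in $\Kb(\chi)$, we have $B=\C+\mathfrak mB$. By induction
on the degree, the centre maps onto $B$. Thus $B$ is a commutative connected
graded algebra. It has finite global dimension by Theorem~\ref{thm:sod}, so it is
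a polynomial ring.

Let $J$ be the ideal of $A$ generated by the central idempotents of $\C G$
belonging to the characters $\mu$ with $c(\mu)<c(\chi)$, and let $e\in\C G$ be a
primitive idempotent for $\chi$. Then $B=e(A/J)e$. So $X\mapsto eX$ is a bijection
from the simple $A$-modules with $JX=0$ and $eX\ne0$ to the simple $B$-modules.

The simple $A$-modules are the modules
$X(v,\varphi)=A\otimes_{S\rtimes G_v}\varphi$, where $v\in V^*$, $G_v$ is its
stabiliser and $\varphi\in\Irr G_v$. Two of them are isomorphic precisely when the
pairs $(v,\varphi)$ are conjugate. The $G_v$ are the parabolic subgroups, and
$X(v,\varphi)$ affords $\Ind_{G_v}^G\varphi$. Hence the points of $\Spec B$
correspond to the classes of pairs $(v,\varphi)$ such that $(G_v,\varphi)$ leads
to $\chi$. The simple $B$-modules have dimension 1, so $\chi$ occurs once in each
of these induced characters.

Let $U=\Fix_{V^*}(P)$. The image of the finite map $\Spec B\to V^*/G$ consists of
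the orbits of those $v$ for which $G_v$ occurs in a pair leading to $\chi$. By the
choice of $P$, it follows that $\dim B=\dim U$. The $A$-module
$X=A\otimes_{S\rtimes P}(\C[U]\otimes\psi)$ is annihilated by $J$, and $eX$ is
free of rank 1 over $\C[U]$. The action of $B$ on $eX$ therefore defines a
morphism $f:U\to\Spec B$ over $V^*/G$. This morphism is finite, and so it is
surjective, because $\Spec B$ is irreducible of dimension $\dim U$.

If $G_v=P$, then $f(v)$ is the point corresponding to $X(v,\psi)$. Surjectivity
now shows that any other pair of least rank which leads to $\chi$ is conjugate to
$(P,\psi)$, and (i) follows. Moreover, two points with stabiliser $P$ have the
same image under $f$ if and only if they lie in the same orbit of $H_\psi$. Thus
$f$ induces a finite birational morphism $U/H_\psi\to\Spec B$. It is an
isomorphism because $B$ is normal. As $U$ is dual to $\Fix_V(P)$, this proves
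(ii). A finite linear group whose invariants form a polynomial ring is generated
by reflections \cite{LT}, and (iii) follows.
\end{proof}

\begin{example}
The conclusion (iii) does not hold for arbitrary pairs. If $G=W(E_6)$ and $P$ has
type $A_2$, the tables of \cite{KT} show that $H$ is not a reflection group on
$\Fix_V(P)$, whereas $H_\psi=H$ for all $\psi$. So, for every real parameter,
this subgroup never arises from a smooth point in Theorem~\ref{thm:para}.
\end{example}

\section{The tables}\label{sec:tab}
We illustrate the results with the primitive group $G=G_4$, of order 24 and
rank~2. Let $\varepsilon$ be the determinant, put $\phi_i=V\otimes\varepsilon^i$,
and let $\theta$ be the irreducible character of degree 3. Then
\[
 V\otimes\phi_i=\theta+\varepsilon^{i+1},\qquad
 V\otimes\theta=\phi_0+\phi_1+\phi_2,\qquad
 E(q)=1-q\phi_0+q^2\varepsilon .
\]
Choose $\kappa$ so that $c$ takes the values $-8$, $-2$, $10$ on $1$,
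$\varepsilon$, $\varepsilon^2$. The seven values of $c$ are then distinct, and so
the families are singletons.

Row $\chi$ of Table~\ref{tbl:mac} lists the coefficients of $\Mac_\chi$. Each row
can be checked against Theorem~\ref{thm:mac}(i) and (ii) using the formulas above.
The scalar is fixed by the constant term and the bound $\dim L_0(\chi)\le24$.
Setting $t=0$ gives the matrix $\Pi^+$ of Green functions.

Every $L_0(\chi)$ has dimension 24, so Theorem~\ref{thm:para} applies to all seven
characters. Table~\ref{tbl:para} records the result. The derived category is
decomposed into those of a plane, two lines and four points.

\begin{table}[ht]\footnotesize
\caption{The Macdonald polynomials of $G_4$}\label{tbl:mac}
\medskip\centering
\begin{tabular}{cccccccc}
\toprule
$\chi$&$1$&$\phi_0$&$\varepsilon$&$\theta$&$\phi_2$&$\phi_1$&$\varepsilon^2$\\
\midrule
$1$&$1$&$q+q^3$&$q^4$&$q^2+q^4+q^6$&$q^3+q^5$&$q^5+q^7$&$q^8$\\
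$\phi_0$&$q^2t$&$1+q^3t$&$q$&$q+q^3+q^4t$&$q^2+q^5t$&$q^2+q^4$&$q^5$\\
$\varepsilon$&$q^5t^3$&$q^2t+q^3t^2$&$1$&$q^2+q^3t+q^4t^2$&$q^4t+q^5t^2$&$q+q^3$&$q^4$\\
$\theta$&$qt$&$t+qt^2$&$t^2$&$1+qt+q^2t^2$&$q+q^2t$&$q+qt^2$&$q^2$\\
$\phi_2$&$t$&$t^2+qt^3$&$qt^4$&$t+qt^2+q^2t^3$&$1+q^2t^2$&$qt+q^2t^4$&$q^2t$\\
$\phi_1$&$qt^4$&$t^2+qt^5$&$t^3$&$t+qt^2+qt^4$&$qt+qt^3$&$1+qt^3$&$q$\\
$\varepsilon^2$&$t^4$&$t^5+t^7$&$t^8$&$t^2+t^4+t^6$&$t+t^3$&$t^3+t^5$&$1$\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]\small
\caption{The parabolic subgroups attached to the characters of $G_4$}\label{tbl:para}
\medskip\centering
\begin{tabular}{cccccccc}
\toprule
$\chi$&$1$&$\phi_0$&$\varepsilon$&$\theta$&$\phi_2$&$\phi_1$&$\varepsilon^2$\\
\midrule
$c(\chi)$&$-8$&$-5$&$-2$&$0$&$1$&$4$&$10$\\
$P$&$\mathbf 1$&$\Z_3$&$G_4$&$\Z_3$&$G_4$&$G_4$&$G_4$\\
$H_\psi$&$G_4$&$\Z_2$&$\mathbf 1$&$\Z_2$&$\mathbf 1$&$\mathbf 1$&$\mathbf 1$\\
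\bottomrule
\end{tabular}
\end{table}

\end{document}
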